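\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Gap}{\mathrm{Gap}}

\begin{document}

\title{The Second-Order Term in the Hardness of\\ Hypergraph Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimum vertex cover in a $k$-uniform hypergraph on $N$ vertices can be
approximated within $k-\Omega(\log\log N/\log N)$, while $k-\eps$ is NP-hard for
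every fixed $\eps>0$. We show that the exponent of $\log N$ in the algorithm is
optimal as $k$ grows. For every $\gamma>0$ there are infinitely many constants
$k$, including all large powers of two, for which no polynomial-time algorithm
achieves the factor $k-(\log N)^{-1+\gamma}$, unless NP has randomized
subexponential-time algorithms. For graphs the same statement is false when
$\gamma<1/2$. Our reduction replaces the Long Code by a locally decodable code
and arranges each hyperedge as a cube tiling with three shifted columns.
\end{abstract}

\section{Introduction}

A \emph{vertex cover} of a hypergraph is a set of vertices that meets every
hyperedge. The E$k$-Vertex-Cover problem asks for a smallest one when all
hyperedges have size $k$. The vertices of a maximal matching give a factor $k$
approximation. On $N$ vertices, Halperin's algorithm \cite{Halperin} improves
this to $k-\Omega(\log\log N/\log N)$. For graphs, Karakostas \cite{Karakostas}
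obtains the better factor $2-\Omega(1/\sqrt{\log N})$.

We now know that no fixed amount can be subtracted from $k$, so the remaining
question is the size of the vanishing term. In particular, one may ask whether
a saving of $1/\sqrt{\log N}$ is also possible for hypergraphs. We show that in
general it is not, and that for large $k$ of a suitable form Halperin's saving
is essentially all that can be had.

\subsection*{Previous Hardness Results}

After work of Trevisan \cite{Trevisan} and Holmerin \cite{Holmerin}, Dinur,
Guruswami, Khot and Regev \cite{DGKR} proved NP-hardness of the factor
$k-1-\eps$ for all $k\ge3$. Khot and Regev \cite{KR} reached $k-\eps$ under the
Unique Games Conjecture. In 2026, Karthik C.\,S.\ and Minzer \cite{KM} proved
$k-\eps$ unconditionally for $k\ge4$. OpenAI then proved the Unique Games
Conjecture \cite{OpenAI-UG}, which settles every $k$, and also gave a direct
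proof for graphs \cite{OpenAI-VC}. These results are stated for fixed $\eps$ and
leave the second-order term open.

\subsection*{Our result and techniques}

Let $k=q_1q_2q_3$, where $q_j=p_j^{m_j}$ are prime powers, and put
$r=\min_j m_j(p_j-1)$. We prove (Theorem~\ref{thm:main}) that, for an absolute
constant $C$ and $r>C$, E$k$-Vertex-Cover is hard to approximate within
\[
 k-(\log N)^{-1+C/r}.
\]
The assumption is
$\mathrm{NP}\not\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$. The term
$C/r$ is $O(k^{-1/3})$ when $k$ is the cube of a prime, and $O(1/\log k)$ when
$k$ is a power of two. By Halperin's algorithm, the exponent $-1+C/r$ cannot be
lowered to $-1$.

The proof in \cite{DGKR} has two parts. A dense family in the Long Code of a
variable contains $k-1$ sets that cover almost all labels. One more vertex,
which does not see that variable, covers the rest. We keep this plan and change
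three things.

\medskip\noindent{\bf A shorter code.~}
In a Long Code of length $R$, a dense family can force a fraction of about
$1/\sqrt R$ of the labels to stay uncovered. A loss of $\eps$ thus costs
$\log N\approx\eps^{-2}$. We use sums of $r$ small tables instead. Lines in this
space act as the queries of a locally decodable code, much as in private
information retrieval \cite{CGKS,KT}. We prove a transportation inequality for
this code. It shows that descriptions of $\eps^{-1-O(1/r)}$ bits are enough to
leave only an $\eps$ fraction uncovered.

\medskip\noindent{\bf No spare vertex.~}
Spending a whole vertex on the uncovered labels is what limits \cite{DGKR} to
$k-1$. Our vertices are boxes in three coordinates, and a hyperedge is a tiling
by $k$ boxes. As in a classical cube tiling (see \cite{SS}), we shift one column
in each of the three directions. Every variable of the hyperedge is then unseen
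by several boxes. These boxes cover its leftover labels with \emph{guards} of
tiny measure.

\medskip\noindent{\bf Hiding the leftover.~}
A guard must look random to the vertex that carries it. This calls for a strong
gap for the vertex expansion of small sets in bipartite graphs. We obtain it by
amplifying the weak gap in Khot's quasi-random PCP \cite{Khot}. Related strong
gaps were derived by Manurangsi \cite{Manurangsi} from the Small Set Expansion
Hypothesis.

\medskip
Three standard tools are used along the way: the dual form of transportation
inequalities \cite{BG}, Marton's coordinate-by-coordinate coupling
\cite{Marton}, and Talagrand's induction for concentration of measure
\cite{Talagrand}.

\subsection*{Location of the gap}

Our instances are unweighted, and the gap is between covers of density
$1/k+\eps$ and $1-\eps$, with $\eps=(\log N)^{-1+C/r}$.

The strongest statement one could hope for is hardness of
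$k-(\log N)^{-1+o(1)}$ for each fixed $k\ge3$, and we do not reach it. Our
exponent becomes tight only as $r$ grows, and prime $k$, for instance, is not
covered. The subexponential assumption is inherited from \cite{Khot}. The rest
of our reduction is deterministic and quasi-polynomial.

\subsection*{Organization}

Section~\ref{sec:cover} proves the transportation inequality.
Section~\ref{sec:gap} builds the expansion gap. Section~\ref{sec:reduction}
constructs the hypergraph and proves the main theorem.

\section{Covering Families}\label{sec:cover}

We write $[n]=\{1,\dots,n\}$. Finite sets carry the uniform probability measure
$\mu$, and $\E$ and norms of functions on them refer to $\mu$ unless indicated.
For a distribution $\nu$, let $D(\nu)=\sum_x\nu(x)\ln(\nu(x)/\mu(x))$. By the
chain rule, if some coordinates of a $\nu$-random point are revealed, the
conditional law of any other coordinates has expected $D$ at most $D(\nu)$. We
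also use the standard inequality
\begin{equation}\label{eq:dv}
 \E_\nu f\le D(\nu)+\ln\E e^f .
\end{equation}
Taking $f=\ln(1/\eta)1_B$ gives
\begin{equation}\label{eq:rare}
 \nu(B)\le\frac{D(\nu)+\ln2}{\ln(1/\eta)}\qquad\text{whenever }\mu(B)\le\eta<1 .
\end{equation}

Fix a prime power $q=p^m\ge3$, an integer $1\le r\le m(p-1)$, and an integer
$L\ge2$. Note that $r<q$. In this section implied constants depend only on $q$.
Choose $\lambda_1,\dots,\lambda_r\in\F_q$ with no nonempty subsequence summing
to zero, by using each element of a basis over $\F_p$ at most $p-1$ times.

\begin{definition}
Let $\cL_q$ be the space of functions $P:[L]^r\to\F_q$ of the form
$P(z)=\alpha_1(z_1)+\dots+\alpha_r(z_r)$. A \emph{word} is an element
$w\in[L]^j$ with $0\le j\le r$. Its \emph{weight} is $L^{-j}$, and $[w]$ is the
set of $z\in[L]^r$ that begin with $w$. The \emph{defect} of a tuple
$(P_t)_{t\in\F_q}$ in $\cL_q$ is a longest word $w$ such that every
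$z\notin[w]$ is a zero of some $P_t$, with ties broken by a fixed rule. The
\emph{cost} of the tuple is the weight of its defect.
\end{definition}

The point of the next lemma is that the bound is linear in $D$, where Pinsker's
inequality would give $\sqrt D$.

\begin{lemma}\label{lem:slot}
Any distributions $(\nu_t)_{t\in\F_q}$ on $\cL_q$ have a coupling of expected
cost $O\bigl(L\sum_tD(\nu_t)+L^{-r}\bigr)$.
\end{lemma}

\begin{proof}
By linear programming duality, the least expected cost is the maximum of
$\sum_t\E_{\nu_t}\varphi_t$ over real functions satisfying
$\sum_t\varphi_t(P_t)\le\cost((P_t)_t)$ for all tuples. Raise each $\varphi_t$
in turn as far as these constraints allow. Its values then lie in an interval
of length $1$. Put $\phi_t=\varphi_t-\E\varphi_t$ and
$\sigma=L^{-r}-\sum_t\E\varphi_t$. Then $|\phi_t|\le1$ and
\begin{equation}\label{eq:dual}
 \sum_t\phi_t(P_t)\le\sigma+\cost((P_t)_t)-L^{-r}.
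\end{equation}
We will show that, for a constant $K\ge1$,
\begin{equation}\label{eq:var}
 \sum_t\E\phi_t^2\le K(L\sigma+L^{-r}).
\end{equation}
This is enough. Apply \eqref{eq:dv} to $\phi_t/(KL)$ and use
$e^x\le1+x+x^2$ for $|x|\le1$, to get
$\E_{\nu_t}\phi_t\le KL\,D(\nu_t)+\E\phi_t^2/(KL)$. Hence
\[
 \sum_t\E_{\nu_t}\varphi_t=L^{-r}-\sigma+\sum_t\E_{\nu_t}\phi_t
 \le KL\sum_tD(\nu_t)+2L^{-r}.
\]
Below, $\partial_\beta f(P)=f(P+\beta)-f(P)$, and elements of $\F_q$ are
identified with constant functions in $\cL_q$.

\medskip\noindent\emph{Step 1: lines.}
Say that $\beta\in\cL_q$ has \emph{depth $j$} if all its zeros lie in $[w]$ for
some word of length $j$. If $\beta(z)\ne0$, then some $P+t\beta$ vanishes at
$z$. So for $\beta$ of depth $j$, the line $(P+t\beta)_t$, in any order, has
cost at most $L^{-j}$.

Suppose $\beta$ has no zeros. For each permutation $\pi$ of $\F_q$, the function
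$P\mapsto\sum_t\phi_{\pi(t)}(P+t\beta)$ has mean zero and, by \eqref{eq:dual},
is at most $\sigma$. Thus $\sigma\ge0$ and this function has $L_1$-norm at most
$2\sigma$. Comparing two permutations that differ by a transposition gives
$\|\partial_\beta(\phi_t-\phi_0)\|_1\le4\sigma$ for every $t$.

Every element of $\cL_q$ is a sum of at most $qr$ functions $c\cdot1[z_i\in J]$.
Since $q\ge3$, each of these is a sum of two elements without zeros. So
$\|\partial_\beta(\phi_t-\phi_0)\|_1=O(\sigma)$ for \emph{all} $\beta$.
Averaging over $\beta$ gives
\begin{equation}\label{eq:same}
 \|\phi_t-\phi_0\|_1=O(\sigma).
\end{equation}

Write $\phi=\phi_0$ and $R_\beta(P)=\sum_t\phi(P+t\beta)$. Call a function $f$
\emph{$j$-small} if $|f|\le O(L^{-j})+\rho$ pointwise, where $\rho\ge0$ and
$\E\rho=O(\sigma)$. A bounded linear combination of boundedly many translates of
$j$-small functions is $j$-small. By \eqref{eq:dual} and \eqref{eq:same}, we
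have $\|R_1\|_1=O(\sigma)$, and $\E(R_\beta-L^{-j})_+=O(\sigma)$ when $\beta$
has depth $j$. The identity $\sum_sR_\beta(P+s)=\sum_tR_1(P+t\beta)$ gives
\[
 -R_\beta(P)\le\sum_{s\ne0}R_\beta(P+s)+\sum_t|R_1(P+t\beta)| .
\]
Therefore $R_\beta$ is $j$-small whenever $\beta$ has depth $j$.

\medskip\noindent\emph{Step 2: derivatives.}
Let $w$ be a word of length $j$ and put $e_i=1[z_i=w_i]\in\cL_q$. For
$u_1,\dots,u_j\in\F_q$, call $\partial_{u_1e_1}\cdots\partial_{u_je_j}\phi$ a
\emph{derivative of order $j$}. We claim that it is $j$-small.

Let $\chi$ be a nontrivial additive character of $\F_q$. For
$c,x\in\F_q^{j+1}$, put $\beta_c=c_0+\sum_{i=1}^jc_ie_i$ and
\[
 \Pi_xf(P)=\E_c\,\overline{\chi(\langle x,c\rangle)}\,f(P+\beta_c).
\]
Then $\phi=\sum_x\Pi_x\phi$, and translation by $\beta_c$ multiplies $\Pi_x\phi$
by $\chi(\langle x,c\rangle)$. So the derivative equals
$\sum_x\prod_{i=1}^j(\chi(u_ix_i)-1)\,\Pi_x\phi$, and only vectors $x$ with
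$x_1,\dots,x_j\ne0$ contribute. If $\langle x,c\rangle=0$, then
$\Pi_x\phi=\Pi_xR_{\beta_c}/q$. It therefore suffices to find, for each
contributing $x$, a vector $c$ orthogonal to $x$ such that $\beta_c$ has depth
$j$.
\begin{itemize}
\item If $x_0=0$, take $\beta_c=1$.
\item If $x_0\ne0$ and $x_i\ne x_0$ for some $i$, take $\beta_c=x_i-x_0e_i$,
which has no zeros.
\item If $x_0=x_1=\dots=x_j$, take $\beta_c=\sum_{i=1}^j\lambda_i(1-e_i)$, which
vanishes only on $[w]$.
\end{itemize}

\noindent\emph{Step 3: a truncated Poincar\'e inequality.}
Let $Q_j$ be the maximum of $\E\min(f^2,L^{-2j})$ over derivatives $f$ of order
$j$. Then $Q_0=\E\phi^2$ and $Q_r\le L^{-2r}$. Fix $j<r$ and a derivative $f$ of
order $j$. Put $\tau=L^{-j}$, and let $\bar f$ be $f$ clipped to
$[-\tau,\tau]$.

The function $\rho(P)=|\sum_tf(P+t)|$ has mean at most
$2^j\|R_1\|_1=O(\sigma)$. For every $P$, some value $f(P+t)$ is at most
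$\rho(P)$ and some is at least $-\rho(P)$. Hence
$|\bar f|\le\max_t|\partial_t\bar f|+\min(\rho,\tau)$, and
\[
 \E\bar f^2\le2\sum_t\|\partial_t\bar f\|_2^2+O(\tau\sigma).
\]
Put $e^{(a)}=1[z_{j+1}=a]$, so that $\sum_{a\in[L]}e^{(a)}=1$. By Parseval's
identity on the group $\cL_q$, the sum $\sum_t\|\partial_{t\beta}\bar f\|_2^2$
is $2q$ times the Fourier weight of $\bar f$ on characters that are nontrivial
on $\F_q\beta$. A character that is nontrivial on the constants is nontrivial on
some $\F_qe^{(a)}$. Thus
\[
 \sum_t\|\partial_t\bar f\|_2^2\le
 \sum_{a\in[L]}\sum_t\|\partial_{te^{(a)}}\bar f\|_2^2 .
\]
Now $f'=\partial_{te^{(a)}}f$ is a derivative of order $j+1$. By Step 2,
$|f'|\le K'\tau/L+\rho'$, with $K'\ge1$ a constant and $\E\rho'=O(\sigma)$. So
\[
 |\partial_{te^{(a)}}\bar f|\le\min(|f'|,2\tau)
 \le\min(|f'|,K'\tau/L)+\min(\rho',2\tau),
\]
and the square of the right side has mean $O(Q_{j+1}+\tau\sigma)$. Altogether,
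\[
 L^jQ_j=O(L^{j+1}Q_{j+1}+L\sigma).
\]
Iterating $r$ times gives $\E\phi^2=O(L^{-r}+L\sigma)$. With \eqref{eq:same} and
$|\phi_t|\le1$, this proves \eqref{eq:var}.
\end{proof}

Let $T=L^r$. A \emph{table} over $\F_q$ is an element of $\cL_q^T$, and we call
its $T$ coordinates \emph{slots}. A \emph{group} is a tuple of $q$ tables
indexed by $\F_q$. It has a defect in each slot, and its \emph{cost} is the
total weight of these defects.

\begin{lemma}\label{lem:tables}
Any distributions $(\nu_t)_{t\in\F_q}$ on tables have a coupling of expected
cost $O\bigl(L\sum_tD(\nu_t)+1\bigr)$.
\end{lemma}

\begin{proof}
Generate the slots in order. At each slot, apply Lemma~\ref{lem:slot} to the $q$
conditional laws, where table $t$ is conditioned on its own earlier slots. Table
$t$ then has law $\nu_t$. By the chain rule, the expected values of $D$ for its
conditional laws sum to $D(\nu_t)$.
\end{proof}

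\section{The Expansion Gap}\label{sec:gap}

\subsection{Starting Point -- The Quasi-Random PCP}

Consider a bipartite graph $G$ with sides $\Omega$ and $\Gamma$, and put
$|G|=|\Omega|+|\Gamma|$. We call elements of $\Omega$ \emph{events} and elements
of $\Gamma$ \emph{alarms}. For $S\subseteq\Omega$, let $\cN(S)\subseteq\Gamma$
be its neighborhood.

\begin{definition}
Let $0<\alpha<a<1$ and $0<b<\beta<1$, with $a$ rational. The problem
$\Gap(a,b;\alpha,\beta)$ is to distinguish the following cases.
\begin{itemize}
\item {\bf Yes:} Some $S\subseteq\Omega$ has $\mu(S)\ge a$ and
$\mu(\cN(S))\le b$.
\item {\bf No:} Every $S\subseteq\Omega$ with $\mu(S)\ge\alpha$ has
$\mu(\cN(S))\ge\beta$.
\end{itemize}
\end{definition}

\begin{theorem}[Khot \cite{Khot}]\label{thm:khot}
For every $\theta>0$ there are an integer $d$, which may be taken as large as we
wish, and a randomized algorithm with the following properties. Given a SAT
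instance of size $n$, it runs in time $2^{O(n^\theta)}$. It outputs a set $\Pi$
and a list of $d$-tuples from $\Pi$, each coordinate of which is uniformly
distributed on $\Pi$. With probability at least $2/3$:
\begin{itemize}
\item {\bf Yes:} If the instance is satisfiable, some half of $\Pi$ contains at
least a $(1-O(1/d))2^{-(d-1)}$ fraction of the tuples.
\item {\bf No:} Otherwise, every half of $\Pi$ contains at most a
$2^{-d}+2^{-20d}$ fraction of the tuples.
\end{itemize}
\end{theorem}

Take the tuples as events and $\Pi$ as the alarms, and join each tuple to its
entries. For large $d$ this is an instance of
\begin{equation}\label{eq:khotgap}
 \Gap\bigl(\tfrac32\cdot2^{-d},\ \tfrac12;\ \tfrac54\cdot2^{-d},\
 \tfrac12+\tfrac{2^{-d}}{8d}\bigr).
\end{equation}
Indeed, adding a $2^{-d}/(8d)$ fraction of $\Pi$ to a set increases the fraction
of tuples inside it by at most $2^{-d}/8$.

\subsection{Amplifying the Gap}

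\begin{lemma}\label{lem:amplify}
There is an absolute constant $L_0$ such that the following holds. For every
problem $\Gap(a,b;\alpha,\beta)$ there is a constant $C$ such that, for every
integer $L\ge L_0$ and $g=\lceil\ln L\rceil$, the problem reduces
deterministically to
\begin{equation}\label{eq:strong}
 \Gap\bigl(g^2/L,\ 30g^2/L;\ e^{-L^2},\ 1/2\bigr).
\end{equation}
The output has size at most $|G|^{L^C}$ and is computed in time
$|G|^{O(L^C)}$.
\end{lemma}

\begin{proof}
By duplicating events we may assume that $a|\Omega|$ is an integer. In the Yes
case we may then take $\mu(S)=a$.

\medskip\noindent\emph{Step 1: powers.}
Fix $\alpha'\in(\alpha,a)$ and put $\eta=1-\alpha/\alpha'$. For $t\ge s\ge0$,
join $\omega\in\Omega^t$ to an element of $\Gamma^s$ if each entry of the latter
is adjacent to some entry of $\omega$. We claim that in the No case, for
$\cA\subseteq\Omega^t$,
\[
 \mu(\cA)\ge(\alpha')^{t-s}\eta^{-s}\quad\Longrightarrow\quad
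 \mu(\cN(\cA))\ge\beta^s .
\]
This is trivial if $s=0$, and vacuous if $t=s>0$. Otherwise we induct on $t$,
using the sections of $\cA$ along the first coordinate. If some section has
measure at least $\mu(\cA)/\alpha'$, apply the case $(t-1,s)$ to it. If not, the
events whose section has measure at least $\eta\mu(\cA)$ form a set of measure
at least $(1-\eta)\alpha'=\alpha$. At least a $\beta$ fraction of the alarms are
adjacent to one of them. For each such first alarm, apply the case $(t-1,s-1)$.

Now choose $s=O(\ln L)$ with $(b/\beta)^s\le L^{-10}$. Then choose $t=O(s)$ so
that $a_1=a^t$ and $\alpha_1=(\alpha')^{t-s}\eta^{-s}$ satisfy $a_1\le1/2$ and
$\alpha_1\le a_1/L$. Put $\Omega_1=\Omega^t$.

\medskip\noindent\emph{Step 2: lists.}
Let $\Lambda$ be the set of lists of $\lceil L^3\beta^{-s}\rceil$ elements of
$\Gamma^s$. Join $\omega\in\Omega_1$ to a list if it is adjacent to one of its
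members. In the Yes case, $S_1=S^t$ has measure $a_1$, and its neighborhood in
$\Lambda$ has measure at most $\lceil L^3\beta^{-s}\rceil b^s\le2L^{-7}$. In the
No case, a set of measure at least $\alpha_1$ is adjacent to all but an
$e^{-L^3}$ fraction of the lists. Hence:
\begin{equation}\label{eq:lists}
 \text{if $\cB\subseteq\Lambda$ and $\mu(\cB)>e^{-L^3}$, then all but an
 $\alpha_1$ fraction of $\Omega_1$ has a neighbor in $\cB$.}
\end{equation}

\noindent\emph{Step 3: the new graph.}
Put $z=1/(2g)$ and $h=4gL^2$. Let $M$ be the largest integer with
$(1-a_1)^M\ge2g^2/L$. Then $a_1M\le\ln L$ and $(1-a_1)^M\le4g^2/L$. The new
events are the elements of $\Omega_1^M\times\Lambda^h$. The new alarms are the
elements of $(\Omega_1\times[g])^M$, and an entry $(\omega,1)$ is called
\emph{blank}. An event and an alarm are adjacent if, for every nonblank entry
$(\omega,c)$ of the alarm, either $\omega$ equals the corresponding entry of the
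event, or $\omega$ is adjacent to one of the $h$ lists. Since $M$, $h$ and the
list length are $L^{O(1)}$, the size and time bounds hold.

In the Yes case, take the events with no entry in $S_1$ and no list in
$\cN(S_1)$. Their measure is at least $(1-a_1)^M(1-2hL^{-7})\ge g^2/L$. An
adjacent alarm has no nonblank entry from $S_1$. The measure of such alarms is
\[
 (1-a_1+a_1/g)^M\le(1-a_1)^Me^{2a_1M/g}\le4e^2g^2/L\le30g^2/L .
\]

In the No case we prove the following, for $m\le M$ and $j\le h$, with adjacency
defined in the same way. \emph{If $\cE\subseteq\Omega_1^m\times\Lambda^j$ is
nonempty, the fraction of $(\Omega_1\times[g])^m$ with no neighbor in $\cE$ is
at most}
\[
 m\alpha_1+e^{-zj}/\mu(\cE).
\]
For $m=M$, $j=h$ and $\mu(\cE)\ge e^{-L^2}$, this is at most
$(\ln L)/L+e^{-L^2}\le1/2$, as required.

We induct on $m$. The statement is trivial if $m=0$ or $\mu(\cE)\le e^{-zj}$, so
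assume otherwise; in particular $j\ge1$. Let $\cE_\omega$ be the sections along
the first coordinate, and let $\cE_*$ be a largest one. Put $\mu_*=\mu(\cE_*)$
and $y(\omega)=\mu(\cE_\omega)/\mu_*$. Let $\cB$ be the set of values of the
last list for which the section of $\cE_*$ has measure at least $(1-z)\mu_*$.
Then $\mu(\cB)\ge z\mu_*\ge ze^{-2L^2}>e^{-L^3}$.

Condition on the first entry of the alarm. In each of the following cases,
induction bounds the conditional fraction with no neighbor by
$(m-1)\alpha_1+\kappa e^{-zj}/\mu_*$.
\begin{itemize}
\item If the entry is blank, use $\cE_*$. This gives $\kappa=1$.
\item If it is a nonblank $\omega$ with $y(\omega)>0$, use $\cE_\omega$. This
gives $\kappa=1/y(\omega)$.
\item If it is a nonblank $\omega$ with a neighbor in $\cB$, we may instead use
the section of $\cE_*$ at that list. This gives $\kappa=\kappa_0:=e^z/(1-z)$.
\end{itemize}
By \eqref{eq:lists}, the last option is available for all but an $\alpha_1$
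fraction of the $\omega$. On $[0,1]$ we have
$\min(1/y,\kappa_0)\le1+\kappa_0(1-y)$. Also
$(1-1/g)\kappa_0\le(1-z)e^z\le1$. So the overall fraction with no neighbor is at
most
\[
 m\alpha_1+\frac{e^{-zj}}{\mu_*}(2-\E y)
 \le m\alpha_1+\frac{e^{-zj}}{\mu_*\,\E y}
 =m\alpha_1+\frac{e^{-zj}}{\mu(\cE)}. \qedhere
\]
\end{proof}

The exponent $C$ depends on the initial gap, but a second application removes
this dependence.

\begin{corollary}\label{cor:gap}
There is an absolute constant $C_1$ such that the following holds. For every
problem $\Gap(a,b;\alpha,\beta)$ there is a constant $K$ such that, for every
integer $L\ge K\log|G|$, the problem reduces to \eqref{eq:strong} in time
$2^{O(L^{C_1})}$, with output of size at most $2^{L^{C_1}}$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:amplify} with $L_0$ in place of $L$, where $L_0$ is large
enough for \eqref{eq:strong} to be a legal problem. The result has size
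$|G|^{O(1)}\le2^L$, and its four parameters are absolute constants. Now apply
the lemma again, with $L$.
\end{proof}

\section{The Hypergraph Construction}\label{sec:reduction}

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that the following holds. Let
$k=q_1q_2q_3$, where $q_j=p_j^{m_j}$ are prime powers, and suppose that
$r=\min_jm_j(p_j-1)>C$. Put $\eps=(\log N)^{-1+C/r}$. Unless
$\mathrm{NP}\subseteq\bigcap_{\xi>0}\mathrm{BPTIME}(2^{n^\xi})$, no
polynomial-time algorithm approximates minimum vertex cover in $N$-vertex
$k$-uniform hypergraphs within $k-\eps$. Nor can such an algorithm distinguish
hypergraphs with a cover of size at most $(1/k+\eps)N$ from those in which every
cover has size at least $(1-\eps)N$.
\end{theorem}

The rest of this section is the proof. Fix a small $\theta>0$. By
Theorem~\ref{thm:khot}, \eqref{eq:khotgap} and Corollary~\ref{cor:gap}, a SAT
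instance of size $n$ yields an instance $(\Omega,\Gamma)$ of \eqref{eq:strong}
with $L=O(n^\theta)$. We may assume that $L$ is large in terms of $k$. From now
on implied constants depend on $k$. Words, tables and $T=L^r$ are as in
Section~\ref{sec:cover}.

\medskip\noindent{\sc Frames.}
A \emph{position} is an index $i\in[r]$ or a pair $(i,a)\in[r]\times[L]$. A
\emph{frame} $X$ holds an event at each position of each of $T$ slots. Given
$S\subseteq\Omega$, let $s$ be the first slot whose positions $1,\dots,r$ all
hold events of $S$. Let $z_i$ be the first $a$ such that position $(i,a)$ of
slot $s$ holds an event of $S$. We say that $X$ \emph{points to} $(s,z)$. If $s$
or some $z_i$ does not exist, $X$ points nowhere. A table $(P_1,\dots,P_T)$
\emph{accepts $S$ on $X$} if $X$ points nowhere, or points to $(s,z)$ with
$P_s(z)=0$.

The \emph{positions of a word} $w$ are $1,\dots,r$ and the pairs $(i,w_i)$ with
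$i\le|w|$. The definitions give the following observation.
\begin{quote}
$(*)$ If no table of a group accepts $S$ on $X$, then there is a slot in which
all positions of the group's defect hold events of $S$.
\end{quote}

\noindent{\sc Guards.}
A \emph{bundle} is a nonempty sequence of at most $k$ words. Its weight is the
sum of their weights. Number the positions that occur in its words as
$1,\dots,h$, in a fixed order. The words then become subsets $J_1,J_2,\dots$ of
$[h]$, and this sequence is the \emph{shape} of the bundle. Since $h\le r(k+1)$,
there are $O(1)$ shapes. The shape determines the weight
$W=\sum_lL^{r-|J_l|}$, and $W\ge L^{-r}$.

A \emph{guard} of this shape is an element of $\Gamma^h$. It is \emph{triggered}
by $S$ if, for some $l$, all its entries indexed by $J_l$ lie in $\cN(S)$. A
\emph{block} is a tuple of $L$ guards of one shape. A \emph{register} $Z$
consists of $\lfloor L^2/W\rfloor$ blocks for each shape, where $W$ is the
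weight of that shape.

\medskip\noindent{\sc Vertices.}
A \emph{body} is a tuple $y=(X_1,F,X_2,G,X_3,H)$, where the $X_j$ are frames and
$F,G,H$ are tables over $\F_{q_1},\F_{q_2},\F_{q_3}$. It \emph{accepts} $S$ if
each of its tables accepts $S$ on its own frame. The vertices are all pairs
$(y,Z)$ of a body and a register. A set $S$ \emph{hits} $(y,Z)$ if $y$ accepts
$S$ or some guard in $Z$ is triggered by $S$.

\medskip\noindent{\sc Hyperedges.}
A set of $k$ vertices is a hyperedge if every $S\subseteq\Omega$ hits at least
one of them.

\medskip
A vertex consists of $O(L^{r+1})$ events, $O(L^{r+1})$ bits of tables and
$O(L^{r+3})$ alarms. Therefore
\begin{equation}\label{eq:size}
 \log N\le L^{r+C_1+4}.
\end{equation}
Removing from $S$ the events that occur in no frame of $k$ given vertices does
not change acceptance and cannot trigger a new guard. So testing a hyperedge
requires only $2^{O(L^{r+1})}$ sets $S$. The hypergraph is thus built in time
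$2^{O(L^{r+C_1+4})}$.

\begin{lemma}[Completeness]\label{lem:complete}
In the Yes case there is a vertex cover of size at most $(1/k+L^{4-r})N$.
\end{lemma}

\begin{proof}
Let $S$ be as in the Yes case of \eqref{eq:strong}. The vertices hit by $S$ form
a cover. A random frame points nowhere with probability at most
$(1-(g^2/L)^r)^T+r(1-g^2/L)^L\le L^{-r}$. A random table over $\F_q$ vanishes at
a given point with probability $1/q$. So a random body accepts with probability
$1/k+O(L^{-r})$.

A random guard of weight $W$ is triggered with probability at most
$\sum_l(30g^2/L)^{|J_l|}\le(30g^2)^{2r}L^{-r}W$. A register has at most $L^3/W$
guards of that shape. Summing over shapes, a random register has a triggered
guard with probability $O(g^{4r}L^{3-r})$.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
In the No case every set of at least $L^{-r}N$ vertices contains a hyperedge.
\end{lemma}

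These two lemmas prove the theorem. The ratio between the two cases exceeds
$k-L^{5-r}$. By \eqref{eq:size}, we have $L^{5-r}\le(\log N)^{-1+C/r}$ for
$C=C_1+9$. A polynomial-time algorithm would therefore decide SAT in randomized
time $2^{O(n^{\theta(r+C_1+4)})}$, and $\theta$ is arbitrary.

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
Let $I$ have measure at least $\delta=L^{-r}$. For a body $y$, put
$\cZ_y=\{Z:(y,Z)\in I\}$. The set $Y$ of bodies with $\mu(\cZ_y)\ge\delta/2$ has
measure at least $\delta/2$. Let $\nu$ be uniform on $Y$, so that
$D(\nu)\le\Delta:=\ln(2/\delta)=O(\ln L)$. We first choose $k$ bodies from $Y$,
and then their registers.

\begin{claim}\label{claim:tiling}
There is a random configuration of six fr	ames, at most $k$ groups of tables each
attached to one of the frames, and $k$ bodies each having law $\nu$, with the
following properties.
\begin{enumerate}
\item[(a)] The expected total cost of the groups is $O(L\ln L)$.
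\item[(b)] For every $S$: if each group has a table that accepts $S$ on the
group's frame, then some body accepts $S$.
\item[(c)] Each frame $X$ is assigned $r$ of the bodies, its \emph{carriers},
and no body is assigned twice. For each carrier $y$ of $X$, the joint law of
$(X,y)$ has $D\le2\Delta$.
\end{enumerate}
\end{claim}

\begin{proof}
Write $\mathbf X=(X_1,X_2,X_3)$. The indices $a,b,c$ range over
$\F_{q_1},\F_{q_2},\F_{q_3}$, and all couplings are those of
Lemma~\ref{lem:tables}.

\begin{enumerate}
\item Draw $(\mathbf X,F^*)$ from its marginal under $\nu$.

\item Draw a group $(H_c)_c$ from a coupling of copies of
$\nu(H\mid\mathbf X,F^*)$.

\item For each $c$, take a coupling of copies of $\nu(F\mid\mathbf X,H_c)$. Draw
a group $(F_{a,c})_a$ from it, conditioned on $F_{0,c}=F^*$. Given
$(\mathbf X,H_c)$, the table $F^*$ already has the correct law, so this group is
distributed as the coupling.

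\item Condition on everything drawn so far. For each $(a,c)\ne(1,1)$, take a
coupling of the laws
\[
 \nu_{a,b,c}=\begin{cases}
 \nu(G\mid\mathbf X,F^*)&\text{if }(a,b)=(0,0),\\
 \nu(G\mid\mathbf X,H_0)&\text{if }(b,c)=(1,0),\\
 \nu(G\mid\mathbf X,F_{a,c},H_c)&\text{otherwise,}
 \end{cases}
\]
as $b$ varies, and draw a group $(G_{a,b,c})_b$ from it as follows. Start with
$(a,c)=(0,0)$, and put $G^*=G_{0,0,0}$ and $G^{**}=G_{0,1,0}$. Draw the other
groups with $a=0$ conditioned on $G_{0,0,c}=G^*$. Draw the other groups with
$c=0$ conditioned on $G_{a,1,0}=G^{**}$. Draw the rest independently. Each
prescribed table has the correct law, so each group is distributed as its
coupling.
\end{enumerate}

The three lines
\[
 \{a=0,\ b=0\},\qquad\{b=1,\ c=0\},\qquad\{a=1,\ c=1\}
\]
in $\F_{q_1}\times\F_{q_2}\times\F_{q_3}$ are pairwise disjoint. Each triple
$(a,b,c)$ off these lines gives an \emph{ordinary} body
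$(X_1,F_{a,c},X_2,G_{a,b,c},X_3,H_c)$, which has law $\nu$.

To the three lines we associate the \emph{faces}
\[
 (X_1,F^*,X_2,G^*),\qquad(X_2,G^{**},X_3,H_0),\qquad(X_1,F_{1,1},X_3,H_1).
\]
A face is a body with one frame $X_j$ and its table missing. Each face, jointly
with $X_j$, has its marginal law under $\nu$. For each face, draw a \emph{new}
frame $X_j'$ from the law of $X_j$ under $\nu$ given the face, using fresh
randomness. Then draw a group on $X_j'$ from a coupling of $q_j$ copies of the
law of the missing table, given the face and $X_j'$. This completes the face to
a \emph{column} of $q_j$ bodies, each of law $\nu$. The column has as many
bodies as its line has points, so there are $k$ bodies in all. The number of
groups is $q_1q_3+q_3+3\le k$.

Every law that was coupled is a conditional law of $\nu$, given data distributed
according to $\nu$. Its expected $D$ is thus at most $\Delta$, and
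Lemma~\ref{lem:tables} gives (a).

For (b), choose $c$ such that $H_c$ accepts, and then $a$ such that $F_{a,c}$
accepts. If $(a,c)\ne(1,1)$, also choose $b$ such that $G_{a,b,c}$ accepts.
Either we have found an accepting ordinary body, or both tables of some face
accept. In the second case a body in the column of that face accepts.

For (c), the carriers of $X_j$ are $r$ bodies from the column that uses $X_j'$;
recall that $r<q_j$. The law of $X_j$ together with the face has $D\le\Delta$.
Given these, the rest of the body has expected $D$ at most $\Delta$. The
carriers of the new frames are $3r$ distinct ordinary bodies, which exist since
$k-q_1-q_2-q_3\ge3r$. An ordinary body has $D\le\Delta$. Given all of steps
1--4, a new frame has expected $D$ at most $\Delta$, and by convexity the same
holds given the ordinary body alone.
\end{proof}

A \emph{demand} $U$ assigns bundles to some of the slots, with total weight at
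most $L^2$. Let $|U|$ be the number of these slots. Given a frame, a guard
\emph{serves} a slot of $U$ if it has the shape of that slot's bundle and, for
each $i$, its $i$th entry is adjacent to the event at the $i$th position of the
bundle. Call a frame \emph{good for $y\in Y$} if, for every nonempty demand $U$,
some register in $\cZ_y$ leaves fewer than $|U|/L$ slots of $U$ unserved.

\begin{claim}\label{claim:guards}
For every $y\in Y$, all but an $e^{-L/4}$ fraction of the frames are good for
$y$.
\end{claim}

\begin{proof}
For $\cA\subseteq\Omega^h$, let $\cN(\cA)\subseteq\Gamma^h$ be its
coordinatewise neighborhood. The No case of \eqref{eq:strong} implies
\begin{equation}\label{eq:product}
 \mu(\cA)\ge he^{-L^2}\quad\Longrightarrow\quad\mu(\cN(\cA))\ge2^{-h}.
\end{equation}
Indeed, for $h\ge2$, the first entries whose section has measure at least
$(h-1)e^{-L^2}$ form a set of measure at least $e^{-L^2}$. Half of the alarms
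are adjacent to this set, and induction on $h$ applies.

Fix a demand $U$ with $|U|=u\ge1$. Since its weight is at most $L^2$, we can
reserve for each of its slots a separate block of the right shape. Reveal the
events of a random frame one slot of $U$ at a time, fixing some of the reserved
blocks as we go.

Let $\rho$ be the measure of $\cZ_y$ conditioned on the blocks fixed so far.
Initially $\rho\ge\delta/2$. At the current slot, let $\cB$ be the set of values
of its block that keep this conditional measure at least $(1-\frac1{2T})\rho$.
If some block in $\cB$ serves the slot, fix one such block. Otherwise the slot
\emph{fails} and its block stays free. There are at most $T$ slots, so
$\rho\ge\delta/4$ throughout. Consequently
$\mu(\cB)\ge\rho/(2T)\ge L^{-2r}/8$.

Let $\cA\subseteq\Omega^h$ be the set of tuples of events for which the slot
would fail. It is determined by the earlier slots. No block in $\cB$ has a guard
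in $\cN(\cA)$. If $\mu(\cA)\ge he^{-L^2}$, then \eqref{eq:product} would give
$\mu(\cB)\le(1-2^{-h})^L<L^{-2r}/8$. So each slot fails with conditional
probability at most $he^{-L^2}\le e^{-L^2/2}$.

The probability of at least $u/L$ failures is therefore at most
$2^ue^{-uL/2}$. At the end $\rho>0$, so the fixed blocks extend to a register in
$\cZ_y$. There are $L^{O(u)}$ demands with $u$ slots, and summing over all
demands gives at most $e^{-L/4}$.
\end{proof}

By Claim~\ref{claim:tiling}(a) and Markov's inequality, the total cost of the
groups is at most $L^2$ with probability $1-o(1)$. By
Claim~\ref{claim:tiling}(c), Claim~\ref{claim:guards} and \eqref{eq:rare}, a
frame fails to be good for a given one of its carriers with probability
$O(\Delta/L)=o(1)$. Fix a configuration in which the total cost is at most $L^2$
and every frame is good for all its carriers.

Consider one of the six frames. In each slot, the defects of the groups attached
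to it form a bundle. This defines a demand with $T=L^r$ slots. Give the first
carrier $y$ a register from $\cZ_y$ that leaves fewer than $L^{r-1}$ slots
unserved. The unserved slots form a new demand, which we pass to the second
carrier, and so on. After $r$ carriers, fewer than one slot remains, so all are
served. Do this for each frame, and give every remaining body $y$ any register
from $\cZ_y$. We obtain $k$ vertices of $I$.

Let $S\subseteq\Omega$ be arbitrary. If every group has an accepting table, then
some body accepts $S$, by Claim~\ref{claim:tiling}(b). Otherwise, by $(*)$, all
positions of some group's defect in some slot hold events of $S$. The guard that
serves this slot is then triggered. In both cases $S$ hits one of the $k$
vertices.

If some of these vertices coincide, add further vertices of $I$ until there are
$k$ distinct ones. They form a hyperedge inside $I$.
\end{proof}

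\end{document}
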